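# Freiman's theorem for field extensions, and intersections of quadrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a $k$-dimensional subspace of an extension of a perfect field, with $\dim S^2\le Ck$. The structure of $S$ was known only in the range $\dim S^2\le 3k-4$. We prove the full analogue of Freiman's theorem. For every $C$, the space $S$ lies in the image of a Riemann–Roch space of dimension at most $(2C)^{O(C)}k$ on a variety of dimension at most $2C-2$. This follows from a degree bound for arbitrary intersections of quadrics. That bound also gives the Eisenbud–Harris conjecture for points in symmetric position, up to a constant factor in the number of points. Finally, the method gives the optimal bound $\exp(O(C))$ in the classical Freiman–Green–Ruzsa theorem.

## 1. Introduction

For subspaces $U,V$ of a commutative algebra, $UV$ is the span of the products $uv$. The letter $c$ denotes a sufficiently large absolute constant, and all implied constants are absolute.

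### 1.1. Subspaces with small square

Freiman's theorem [Fr], extended to all abelian groups by Green and Ruzsa [GR], describes the sets $A$ with $|A+A|\le C|A|$. They are the dense subsets of coset progressions of bounded rank. Bachoc, Couvreur and Zémor [BCZ] began the search for a linear analogue, with a subspace $S$ of a field in place of $A$.

There are linear versions of Kneser's theorem [HLX, BSZ2], Plünnecke's inequality [Le] and Vosper's theorem [BSZ1]. After special cases in [BCZ, We], Couvreur and Zémor proved the linear $3k-4$ theorem.

> **Theorem [CZ].** Let $K$ be perfect and algebraically closed in $F=K(S)$, where $1\in S$ and $\dim S=k$. Suppose $\dim S^2=2k-1+\gamma$ with $0\le\gamma\le k-3$. Then $F$ is a function field in one variable of genus $g\le\gamma$, and $S$ lies in a Riemann–Roch space of dimension at most $k+\gamma-g$.

Tanısalı and Wessel [TW], whose paper was our starting point, study the Riemann–Roch spaces inside $S^2$ in the same range. To our knowledge, no structure theorem was known for any doubling constant $C\ge3$, even for $F=\mathbb C(x)$. We prove one for all $C$.

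For a Cartier divisor $D$ on an integral projective $K$-scheme $Y$, write $L(D)=H^0(Y,\mathcal O_Y(D))\subset K(Y)$. After dividing $S$ by a nonzero element, we may assume $1\in S$.

**Theorem 1.** *Let $K$ be a perfect field and $F/K$ any extension. Let $S\subset F$ be a $K$-subspace with basis $1=s_1,\dots,s_k$, and suppose $\dim S^2\le Ck$. Fix an integer $\tau\ge2$. Then the point $y=(s_1:\dots:s_k)\in\mathbb P^{k-1}(F)$ lies on an integral closed subscheme $Y\subset\mathbb P^{k-1}_K$ with the following properties, where $n=\dim Y$ and $D$ is the divisor $x_1=0$ on $Y$.*

1. *$n\le 2C-2$ and $\deg Y\le(\tau C)^{cC}k$.*
2. *$\dim L(jD)\le\binom{j+n}{n}\deg Y$ for all $j\ge0$.*
3. *Evaluation at $y$ is injective on $L(\tau D)$, and $S\subset\{f(y):f\in L(D)\}$.*

Conversely, these properties bound $\dim S^2/k$ in terms of $C$ and $\tau$. So the theorem characterizes small doubling.

The space $L(D)$ plays the role of a box in $\mathbb Z^n$, and evaluation at $y$ that of a homomorphism to the ambient group. Injectivity corresponds to properness, and the constant field of $Y$ to the finite subgroup. As with progressions in $\mathbb Z$, the dimension $n$ may exceed the transcendence degree of $F$. For example, $\langle x^{i+Mj}:0\le i,j\le r\rangle$ with $M$ large comes from $\mathbb P^1\times\mathbb P^1$.

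Exponential dependence on $C$ is necessary. Let $r>j$, and let $S$ be spanned by the $x^a$ with $a\in\{0,1,\dots,r\}\cup\{2r,4r,\dots,2^jr\}$. Then $C=j+2$ is admissible. By property 3, the lifts $f_a\in L(D)$ of the $x^a$ satisfy the same quadratic relations as the $x^a$, so $f_a=f_1^a$. The poles of $f_1$ then force $\deg Y\ge2^jr\ge2^{C-3}k$.

### 1.2. Intersections of quadrics

Theorem 1 comes from a statement about arbitrary systems of quadrics. The *rank* of a linear subspace of projective space is the dimension of the underlying vector space.

**Theorem 2.** *Over an algebraically closed field, let $Z\subset\mathbb P^{k-1}$ be the zero set of a space of quadrics of codimension $h$ in the space of all quadrics. For every integer $C\ge1$ there is a linear subspace $\Lambda$ of rank at most $h/C$ with the following property. The irreducible components of $Z$ not contained in $\Lambda$ have dimension less than $8C$, and the sum of their degrees is at most $(4C)^{240C}h$.*

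When $h=O(k)$, the nondegenerate components thus have total degree $O(k)$. Bézout's theorem gives only $2^{k-1}$.

One consequence is a $3k-4$ theorem in finite extensions.

**Theorem 3.** *Let $K$ be perfect and $[F:K]=d$. Suppose that $d$ is prime, or that the Galois closure of $F/K$ has group $S_d$. Let $S$ and $y$ be as in Theorem 1, with*
$$\dim S^2=2k-1+\gamma\le3k-4\qquad\text{and}\qquad d\ge ck.$$
*Then $y$ is a smooth point, with residue field $F$, of a geometrically integral curve $Y\subset\mathbb P_K^{k-1}$ of degree at most $k-1+\gamma$. The field $K(Y)$ has genus $g\le\gamma$. The space $S$ lies in the evaluation at $y$ of a Riemann–Roch space of $K(Y)$ of dimension at most $k+\gamma-g$.*

For $\mathbb F_{q^p}/\mathbb F_q$, the previously known case is $\gamma=0$ [BSZ1].

When the group is $S_d$, the conjugates of $y$ are said to be in *symmetric position* [Pe]. The generic hyperplane section of an integral complex curve is the basic example. The Eisenbud–Harris conjecture ([Pe, Conjecture 2.10]; see also [EH, EGH]) concerns $d\ge2r+2\gamma+3$ such points in $\mathbb P^r$ that impose $2r+1+\gamma$ conditions on quadrics, where $\gamma\le r-3$. It asserts that they lie on a curve of degree at most $r+\gamma$.

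This is known for $\gamma=0$ (Castelnuovo), $\gamma=1$ (Fano, Eisenbud–Harris) and $\gamma=2,3$ [Pe]. For general $\gamma$, the known threshold on $d$ is exponential in $r$. Theorem 3 proves the conclusion for all $\gamma$ once $d\ge c(r+1)$.

Eisenbud and Harris were motivated by curves of high genus. For $1\le\alpha\le r-2$, put $\sigma=r-1+\alpha$ and write $d-1=l\sigma+\epsilon$ with $0\le\epsilon<\sigma$. Define
$$\pi_\alpha(d,r)=\sum_{j=1}^{l}(d-j\sigma+\alpha-1)+\max\Big(0,\Big\lfloor\frac{\alpha-r+2+\epsilon}{2}\Big\rfloor\Big).$$

**Theorem 4.** *An integral nondegenerate curve in $\mathbb P^r_{\mathbb C}$ of degree $d\ge cr^2$ and arithmetic genus greater than $\pi_\alpha(d,r)$ lies on a surface of degree at most $r-2+\alpha$.*

This was known for $d\ge2^{r+1}$, $r\ge8$ [EH], and is conjectured for $d\ge2r+2\alpha-1$.

### 1.3. Abelian groups

A *coset progression* of rank $n$ is a set
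$$a+H+\Big\{\sum_{i=1}^n m_iv_i:0\le m_i<N_i\Big\},$$
where $H$ is a finite subgroup. Its *size* is $|H|\prod N_i$.

**Theorem 5.** *Let $A$ be a finite nonempty subset of an abelian group with $|A+A|\le C|A|$. Then $A$ is contained in a coset progression of rank at most $cC$ and size at most $\exp(cC)|A|$.*

Both bounds are optimal up to the value of $c$, as $\{0,e_1,\dots,e_n\}\subset\mathbb Z^n$ shows.

After work of Chang [Ch], Green–Ruzsa [GR] and Schoen [Sc], Sanders [Sa] obtained the size $\exp(O(C\log^{O(1)}2C))|A|$. Cwalina and Schoen [CS] obtained linear rank. For $\mathbb Z$, a bound $\exp(O(C\log C))|A|$ is attributed to Konyagin in [Se]. The best results on covering $A$ by translates of a progression are Raghavan's [Ra]. However, Chang's covering lemma gives only $\exp(O(C\log C))$, even if one assumes the polynomial Freiman–Ruzsa conjecture. Bounds exponential in $C$ were known in groups of bounded exponent [GT, EL, PF].

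### 1.4. Method and limitations

We first pass to a large *stable* subspace. There, the ideal of a suitable set $E$ of points is generated in degree three by only $O(C)$ linear forms (§2). Hence each suitable set of isolated points can be encoded as a rigid solution of a small bilinear system. Bézout's theorem bounds the number of these *sets*, and taking the $|E|$-th root bounds the number of points (§3). The case $E=\emptyset$ of the generation lemma is the new input for Theorem 5.

We do not know whether $\exp(O(C))$ is the true order in Theorems 1 and 2. The progression in Theorem 5 is not claimed to be proper. We do not obtain the exact thresholds conjectured by Eisenbud and Harris, and we do not address the specific conjecture of [TW].

We use Bézout's theorem in the following form. *Intersecting a projective algebraic set with a linear space does not increase the sum of the degrees of its irreducible components.* This follows by cutting with one hyperplane at a time.

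## 2. Stable subspaces

In this section $\Omega$ is an algebraically closed field, $R$ is a commutative $\Omega$-algebra, and all subspaces are finite-dimensional.

Call $T\subset R$ *$\lambda$-stable* if
$$\dim T^2/U^2\le\lambda\dim T/U\qquad\text{for every subspace }U\subset T.$$
Stability persists under extension of $\Omega$. Indeed, the violating subspaces of a given dimension form a closed subscheme of a Grassmannian. That subscheme has no $\Omega$-point, so it is empty.

The first lemma combines an argument of Flanders [Fl] with a minimization of the kind used by Hamidoune and Petridis.

**Lemma 6.** *Let $S\subset R$ have $\dim S^2=h$, and let $C\ge1$ be an integer. There is a subspace $T\subset S$ of codimension at most $h/(2C)$ such that*
$$\dim T^2/U^2+\dim ST/SU\le8C\dim T/U\quad\text{for all }U\subset T,\tag{1}$$
$$\dim T^4S^2\le(4C)^4h.\tag{2}$$

*Proof.* Let $r_j$ be the maximum of $\dim(v_1S+\dots+v_jS)$ over $v_i\in S$. Since $r_0=0$ and $r_{4C}\le h$, some $j$ with $1\le j\le4C$ has $r_j-r_{j-1}\le h/(4C)$. Choose $v_1,\dots,v_j$ general, let $V$ be their span, and put
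$$T_0=\{t\in S:v_jt\in v_1S+\dots+v_{j-1}S\}.$$
This subspace has codimension $r_j-r_{j-1}$ in $S$.

Let $t\in T_0$ and $s\in S$. For $\varepsilon\ne0$, the product $st$ lies in $\sum_{i<j}v_iS+(v_j+\varepsilon s)S$. Hence
$$\dim\Big(\langle st\rangle+\sum_{i<j}v_iS+(v_j+\varepsilon s)S\Big)\le r_j.$$
This is a closed condition on $\varepsilon$, so it holds at $\varepsilon=0$. Thus $st\in VS$.

We have shown that $T_0S\subset VS$. Iterating gives $T_0^4S^2\subset V^4S^2$, so (2) holds for every $T\subset T_0$.

Now choose $T\subset T_0$ minimizing $\dim T^2+\dim ST-8C\dim T$. Comparison with $U$ gives (1). Comparison with $T_0$ gives $8C\dim T_0/T\le2h$. So the total codimension is at most $h/(2C)$. ∎

A *point* is an $\Omega$-algebra homomorphism $p:R\to\Omega$, written $f\mapsto f(p)$. For a finite set $E$ of points and a subspace $U$, let $U(-E)$ be the subspace of $U$ vanishing on $E$.

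Call $E$ *good for $T$* if the evaluation map $T\to\Omega^E$ is onto and
$$T(-E)\,T=(T^2)(-E).$$
The empty set is good. For good $E$, choose $x_p\in T$ with $x_p(q)=\delta_{pq}$ for $p,q\in E$. Then
$$x_pT(-p)\subset T(-E)T,\qquad T^3=T(-E)T^2\oplus\langle x_p^3:p\in E\rangle.\tag{3}$$

**Lemma 7 (generation).** *Let $T$ be $\lambda$-stable, let $E$ be good for $T$, and let $\nu>2\lambda$ be an integer. If $W$ is spanned by $\nu$ general elements of $T(-E)$, then $WT^2=T(-E)T^2$.*

*Proof.* Let $(a_j)$ be a basis of $T(-E)$. Put $w_i=\sum_jz_{ij}a_j$ for $1\le i\le\nu$, where the $z_{ij}$ are indeterminates, and extend scalars to $\Omega(z_{ij})$. It suffices to prove the equality for the span $W$ of these generic elements.

Let $\psi$ be a linear functional on $T^3$ that kills $WT^2$. Put
$$U=\{t\in T:\psi(t\,T(-E)T)=0\},\qquad\rho=\dim T/U.$$
We must show that $\rho=0$.

*Removing the contribution of $E$.* For $t\in U$, the functional $f\mapsto\psi(tf)$ on $T^2$ kills $(T^2)(-E)$. So
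$$\psi(tf)=\sum_{p\in E}c_p(t)f(p)$$
for some linear functionals $c_p$ on $U$. Computing $\psi(tt'x_p)$ in two ways gives
$$c_p(t)\,t'(p)=c_p(t')\,t(p)\qquad(t,t'\in U).$$

Let $E_0$ be the set of $p\in E$ that vanish on $U$. The points of $E$ are independent functionals on $T$, so $|E_0|\le\rho$. For $p\in E\setminus E_0$, the last identity shows that $c_p(t)=\gamma_p\,t(p)$ for a scalar $\gamma_p$. Put
$$\psi'=\psi-\sum_{p\in E\setminus E_0}\gamma_p\,p,\qquad U'=\{t\in T:\psi'(tT^2)=0\}.$$
Then $\psi'=\psi$ on $T(-E)T^2$. Moreover, $U'$ contains every $t\in U$ with $c_p(t)=0$ for all $p\in E_0$. Hence $\dim T/U'\le2\rho$, and stability gives
$$\dim T^2/U'^2\le2\lambda\rho.\tag{4}$$

*Differentiating.* Suppose that $t_1,\dots,t_\nu\in T$ and $f=\sum_lw_lt_l\in U'^2$. The derivation $\partial=\partial/\partial z_{ij}$ acts on coefficients and preserves $T$. Therefore $\partial f\in U'T$. On the other hand,
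$$\partial f=a_jt_i+\sum_lw_l\,\partial t_l.$$
So $a_jt_i\in U'T+WT$, and hence $\psi(a_jt_iT)=\psi'(a_jt_iT)=0$. This holds for all $i$ and $j$, so every $t_i$ lies in $U$.

Thus the map $T^{\oplus\nu}\to T^2/U'^2$, $(t_l)\mapsto\sum w_lt_l$, has kernel contained in $U^{\oplus\nu}$. By (4), $\nu\rho\le2\lambda\rho$. Hence $\rho=0$. ∎

## 3. Proof of Theorem 2

Let $\Omega$ be the ground field, $S$ the space of linear forms, and $I$ the given space of quadrics. Put $R=\operatorname{Sym}(S)/(I)$. Products are taken in $R$, so $\dim S^2=h$. We may assume $h\ge1$.

Take $T$ from Lemma 6, and let $T^\perp\subset S^*$ be its annihilator. Put
$$m=\Big\lceil\frac{h}{16C^2}\Big\rceil,\qquad e=\Big\lceil\frac{m^2}{2h}\Big\rceil\ge\frac{h}{512C^4},\qquad\nu=16C+1.$$

**Proposition 8.** *Let $Z'\subset Z$ be the zero set of a space of quadrics $I'\supset I$. There is a linear space $\Lambda'\supset T^\perp$ with $\dim\Lambda'/T^\perp<m$ that contains all but at most $(4C)^{238C}m$ of the isolated points of $Z'$.*

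The isolated points need not be reduced.

*Proof.* Let $\Gamma$ be the set of isolated points of $Z'$. Choose $u\in S$ vanishing at none of them, and scale each $p\in\Gamma$ so that $u(p)=1$. Each $p$ is then a point of $R$.

Let $N$ be the minimum of $|\Gamma\setminus\Lambda'|$ over all $\Lambda'\supset T^\perp$ with $\dim\Lambda'/T^\perp<m$. We may assume $N\ge1$. Let $\mathcal E$ be the family of $e$-element subsets of $\Gamma$ that are good for $T$. We bound $|\mathcal E|$ from both sides.

**Step 1: $|\mathcal E|\ge(N/m)^e$.** Choose $p_1,\dots,p_m$ successively, with $p_j$ uniformly distributed on the points of $\Gamma$ outside $T^\perp+\langle p_1,\dots,p_{j-1}\rangle$. There are at least $N$ choices at each step. So a fixed $e$-element set is contained in $\{p_1,\dots,p_m\}$ with probability at most $(m/N)^e$. It is enough to show that every outcome contains a member of $\mathcal E$.

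The $p_i$ are independent on $T$, so there are $x_i\in T$ with $x_i(p_j)=\delta_{ij}$. Among the products $x_ix_j$ with $i\ne j$, choose a basis of their span. Regard it as the edge set of a graph on $\{p_1,\dots,p_m\}$. These products vanish at all the $p_i$, so there are at most $h-m$ edges. By Turán's theorem, the graph has an independent set of size at least $m^2/(2(h-m)+m)$. It therefore has one, say $E$, of size $e$.

Every edge has an endpoint outside $E$, so its product lies in $T(-E)T$. Hence all the $x_ix_j$ with $i\neq j$ lie in $T(-E)T$. It follows that $T^2=T(-E)T+\langle x_p^2:p\in E\rangle$, so $E$ is good.

**Step 2: few generators.** For $w=(w_1,\dots,w_\nu,w_1',\dots,w_\nu')\in T^{\oplus\nu}\oplus S^{\oplus\nu}$, put
$$J(w)=\sum_iw_iT^2S+\sum_iw_i'T^3\subset T^3S.$$
For $E\in\mathcal E$, put $B_E=\langle x_p^3:p\in E\rangle$. We claim that a general $w\in T(-E)^{\oplus\nu}\oplus S(-E)^{\oplus\nu}$ satisfies
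$$x_p^3S(-p)\subset J(w)\quad(p\in E),\qquad T^3S=J(w)+uB_E.\tag{5}$$

By (1), $T$ is $8C$-stable. So Lemma 7 gives $T(-E)T^2S\subset J(w)$.

By (1) again, $\dim\big(ST/(S\,T(-p))\big)\le8C\le\nu$. So for general $w_i'$, the elements $x_pw_i'$ span the image of $x_pS(-E)$ in this quotient. Since $S(-p)=S(-E)+T(-p)$, we obtain
$$x_pS(-p)\subset\langle x_pw_1',\dots,x_pw_\nu'\rangle+S\,T(-p).$$
Multiplying by $x_p^2$ and using the first part of (3) proves the first part of (5). The second part of (5) then follows from the second part of (3).

**Step 3: a bilinear system.** Choose an $e$-dimensional subspace $L\subset T$ such that $L\to\Omega^E$ is bijective for every $E\in\mathcal E$. Choose a general $w^0\in T^{\oplus\nu}\oplus S^{\oplus\nu}$, and put
$$\mathcal W=w^0+L^{\oplus2\nu}.$$

For each $E\in\mathcal E$, exactly one $w_E\in\mathcal W$ has all its entries vanishing on $E$. The map $w^0\mapsto w_E$ is a linear surjection onto $T(-E)^{\oplus\nu}\oplus S(-E)^{\oplus\nu}$. Since $\mathcal E$ is finite, we may assume that every $w_E$ satisfies (5).

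The tuple $w_E$ determines $E$. Indeed, suppose $w_E=w_{E'}$ and $q\in E'$. Then $q$ kills $J(w_E)$ but not $T^3S$. By (5), $x_p(q)\ne0$ for some $p\in E$. Then $q$ kills $S(-p)$, so $q=p$.

Now define
$$\mathcal X=\big\{(w,\psi)\in\mathcal W\times(T^4S^2)^*:\ \psi(TS\,J(w))=0,\ \ \psi(T^4I')=0\big\}.$$
It contains the point $\xi_E=\big(w_E,\sum_{p\in E}p\big)$ for each $E\in\mathcal E$.

**Step 4: rigidity.** *If an irreducible component $\mathcal Y$ of $\mathcal X$ contains $\xi_E$, then $w=w_E$ on all of $\mathcal Y$.*

The equality in (5) says that a certain linear map, whose matrix is polynomial in $w$, is surjective at $w_E$. Fix a maximal minor that is nonzero there. Let $\mathcal U\subset\mathcal Y$ be the open set where this minor is nonzero and the matrix $\big(\psi(u^2x_px_q^3)\big)_{p,q\in E}$ is invertible. This matrix is the identity at $\xi_E$, so $\xi_E\in\mathcal U$. On $\mathcal U$ we have
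$$\beta\in B_E\ \text{ and }\ \psi(Tu^2\beta)=0\quad\Longrightarrow\quad\beta=0.\tag{6}$$

By Cramer's rule there are operators $X_s\in\operatorname{End}(B_E)$, linear in $s\in S$ and regular on $\mathcal U$, such that
$$s\beta\equiv uX_s\beta\pmod{J(w)}\qquad(\beta\in B_E).$$
For $s,s'\in S$ and $t\in T$, the equation $\psi(TS\,J(w))=0$ gives
$$\psi(tus\beta)=\psi(tu^2X_s\beta),\qquad\psi(tss'\beta)=\psi(tu^2X_sX_{s'}\beta).$$
Together with (6) and $\psi(T^4I')=0$, these identities show that at every point $(w,\psi)\in\mathcal U$:

- the operators $X_s$ commute, and $X_u=1$;
- they satisfy every quadric in $I'$;
- $X_s=0$ whenever $s$ is an entry of $w$, since then $s\beta\in J(w)$.

So each joint eigenvalue of the $X_s$ is a point of the affine set $Z'\cap\{u=1\}$, and all entries of $w$ vanish at it. At $\xi_E$, (5) and (6) give $X_sx_p^3=s(p)x_p^3$. The joint eigenvalues there are the points of $E$.

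Fix $p\in E$. Since $p$ is isolated, some polynomial $f$ equals $1$ at $p$ and $0$ on the rest of $Z'\cap\{u=1\}$. All eigenvalues of $f(X)$ lie in $\{0,1\}$. Its characteristic polynomial therefore takes finitely many values on the irreducible variety $\mathcal U$, so it is constant. It has the root $1$ at $\xi_E$, hence everywhere on $\mathcal U$.

Thus $p$ is a joint eigenvalue at every point of $\mathcal U$. So $w$ vanishes on $E$ throughout $\mathcal U$, which means $w=w_E$. Since $\mathcal U$ is dense in $\mathcal Y$, the claim follows.

**Step 5: counting.** By Steps 3 and 4, $\mathcal X$ has at least $|\mathcal E|$ irreducible components. It lies in $\mathbb A^a\times\mathbb A^b$, where
$$a=2\nu e\le34Ce,\qquad b\le(4C)^4h\le2^{17}C^8e.$$
Its equations have degree at most one in each of the two groups of variables. So $\mathcal X$ is open in a linear section of the Segre variety $\mathbb P^a\times\mathbb P^b$, which has degree $\binom{a+b}{a}$. Bézout's theorem gives
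$$\Big(\frac Nm\Big)^e\le\binom{34Ce+2^{17}C^8e}{34Ce}\le\big(3(1+2^{12}C^7)\big)^{34Ce}\le(4C)^{238Ce}.$$
Taking $e$-th roots finishes the proof. ∎

*Proof of Theorem 2.* We first bound dimensions. Let $p\in Z$ lie outside $T^\perp$, and choose $x\in T$ with $x(p)=1$. We have $S\,T(-p)=xT(-p)+S(-p)T(-p)$. So (1) gives
$$\dim\frac{ST}{S(-p)T(-p)}\le\dim\frac{ST}{S\,T(-p)}+\dim\frac{T^2}{T(-p)^2}\le8C.$$
Division by $x^2$ maps the quotient on the left onto $\mathcal O_{Z,p}/\mathfrak m_p^2$. Hence $\dim_pZ<8C$.

For $0\le n<8C$, let $Z_n$ be the intersection of $Z$ with $n$ general quadrics. By Bertini's theorem, each $n$-dimensional component $Y$ of $Z$ meets these quadrics in $2^n\deg Y$ distinct points. These points lie on no other component of $Z$, so they are isolated in $Z_n$.

Let $\Lambda_n$ be the space given by Proposition 8 for $Z_n$, and put $\Lambda=\sum_n\Lambda_n$. It contains $T^\perp$, and its rank is at most $h/(2C)+8C(m-1)\le h/C$.

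Suppose that $Y\not\subset\Lambda$. We claim that at least $\deg Y$ of its $2^n\deg Y$ points lie outside $\Lambda$. This is clear for $n=0$. For $n\ge1$, choose a hyperplane $H\supset\Lambda$ not containing $Y$. By Bézout's theorem in the quadratic Veronese embedding, $Y\cap H$ contains at most $2^{n-1}\deg Y$ of the points. This proves the claim.

The sum of the degrees of the components not contained in $\Lambda$ is therefore at most $8C\,(4C)^{238C}m\le(4C)^{240C}h$. ∎

## 4. Proof of Theorem 1

Let $Z\subset\mathbb P_K^{k-1}$ be defined by all quadrics over $K$ that vanish at $y$. Their codimension is $h=\dim S^2\le Ck$. Let $Y_0$ be an irreducible component of $Z$ through $y$, with its reduced structure, and put $n_0=\dim Y_0$.

No nonzero linear form over $K$ vanishes at $y$. Since $K$ is perfect, $Y_0$ is geometrically reduced. So $Y_0(\bar K)$ contains linearly independent points $p_1,\dots,p_k$.

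**Dimension.** Work over $\bar K$, in coordinates $z_i$ dual to the $p_i$. Among the products $z_iz_j$ with $i\ne j$, choose a basis of their span modulo the quadrics defining $Z$. This gives a graph on $k$ vertices with $h-k$ edges.

In the chart $z_i=1$, each $z_j$ with $j\ne i$ is a linear combination of the edge monomials. Those not incident to $i$ lie in $\mathfrak m_{p_i}^2$. So the vertex $i$ has degree at least $\dim\mathfrak m_{p_i}/\mathfrak m_{p_i}^2\ge n_0$. Hence $kn_0\le2(h-k)$, and $n_0\le2C-2$.

**Degree.** Apply Theorem 2 to $Z_{\bar K}$ with parameter $C'=\lceil2C\rceil$. The resulting space $\Lambda$ has rank at most $k/2$.

The geometric components of $Y_0$ are components of $Z_{\bar K}$. They have equal degree, and $\operatorname{Gal}(\bar K/K)$ permutes them transitively. For each $i$, choose one of them, $Y_i$, containing $p_i$.

For every Galois automorphism $\theta$, the points $\theta p_i$ are independent. So $\theta Y_i\not\subset\Lambda$ for at least $k/2$ indices $i$. Averaging over $\theta$ shows that at least half of the geometric components are not contained in $\Lambda$. Therefore
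$$\deg Y_0\le2(4C')^{240C'}Ck.$$

**Injectivity.** Consider the integral closed subschemes $Y\subset Y_0$ through $y$ that satisfy
$$\deg Y\le\tau^{\,n_0-\dim Y}\deg Y_0,$$
and choose one of minimal dimension. It has property 1.

Suppose that a nonzero section of $\mathcal O_Y(\tau)$ vanished at $y$. Its zero scheme would be a divisor of degree $\tau\deg Y$. A component of this divisor through $y$ would contradict minimality. So evaluation at $y$ is injective on $L(\tau D)$. The functions $x_i/x_1\in L(D)$ take the values $s_i$ at $y$, which completes property 3.

**Sections.** We prove property 2 for every integral $Y\subset\mathbb P^{k-1}$ over any field, by induction on $n$. It is clear for $n=0$.

For $n\ge1$, adjoin the coefficients of a generic hyperplane to the ground field, and let $Y'$ be the resulting hyperplane section. The incidence scheme of points of $Y$ and linear forms vanishing at them is a vector bundle over $Y$, so it is integral. Its generic fibre over the space of linear forms is $Y'$. Thus $Y'$ is integral, of dimension $n-1$ and degree $\deg Y$. We have $h^0(\mathcal O_Y(-1))=0$ and
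$$h^0(\mathcal O_Y(j))-h^0(\mathcal O_Y(j-1))\le h^0(\mathcal O_{Y'}(j))\le\binom{j+n-1}{n-1}\deg Y.$$
Summing over $j$ completes the proof. ∎

## 5. Finite extensions and Castelnuovo theory

Write $h_V$ for the Hilbert function of $V$. For a general hyperplane $H$ we have the standard inequality
$$h_V(j)-h_V(j-1)\ge h_{V\cap H}(j).\tag{7}$$

We also use the linear Kneser theorem [HLX, BSZ2]. It states that nonzero finite-dimensional subspaces $U,V$ of a field satisfy $\dim UV\ge\dim U+\dim V-\dim M$, where $M$ is the subfield stabilizing $UV$.

*Proof of Theorem 3.* The hypothesis forces $k\ge2$, and $F/K$ has no intermediate field. So $F=K(S)$, and $y$ has $d$ distinct conjugates, which span $\mathbb P^{k-1}$.

Take $Y$ from Theorem 1 with $C=3$ and $\tau=2$. Then $h_Y(2)=\dim S^2$ and $\deg Y=O(k)$. For $c$ large, $\deg Y<d$, so $\dim Y\ge1$.

The stabilizer of a geometric component of $Y$ has index less than $d$ in the Galois group. It therefore acts transitively on the conjugates of $y$. Indeed, for $d$ prime its image contains a $d$-cycle, and in $S_d$ every intransitive subgroup has index at least $d$.

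Thus every geometric component contains all the conjugates of $y$, and so is nondegenerate. By Kneser's theorem over $\bar K$, its Hilbert function in degree two is at least $2k-1$. In particular $\gamma\ge0$. By [CZ] over $\bar K$, each component is a curve.

We next bound the number of singular points of $Y$. The generic hyperplane section of $Y$ is the spectrum of a field $F'$ of degree $\deg Y$ over its ground field. The linear forms give a subspace $S'\ni1$ of dimension $k-1$ that generates $F'$.

If $S'^{\,j+1}\ne F'$, its stabilizer $M$ does not contain $S'$, so $\dim MS'\ge2\dim M$. Kneser's theorem, applied to $S'^{\,j}$ and $MS'$, then gives $\dim S'^{\,j+1}\ge\dim S'^{\,j}+(k-1)/2$. By (7),
$$\chi(\mathcal O_Y)\ge1-\sum_{j\ge1}\big(\deg Y-\dim S'^{\,j}\big)\ge-\frac{2(\deg Y)^2}{k-1}=-O(k).$$
The normalization of $Y_{\bar K}$ has Euler characteristic at most $\deg Y$. So $Y_{\bar K}$ has $O(k)$ singular points.

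For $c$ large this is fewer than $d$, so $y$ is a smooth point. It lies on every geometric component, so $Y$ is geometrically integral.

Finally, apply [CZ] to the span of the $x_i/x_1$ in $K(Y)$. The smallest divisor $\tilde D$ whose Riemann–Roch space contains this span is the pullback of $D$ to the normalization. We obtain $g\le\gamma$ and $\dim L(\tilde D)\le k+\gamma-g$. Riemann's inequality gives $\deg Y=\deg\tilde D\le k-1+\gamma$. ∎

*Proof of Theorem 4.* We use Castelnuovo's inequalities [EH, Chapter 3]. Let $X\subset\mathbb P^r_{\mathbb C}$ be an integral nondegenerate curve of degree $d$ and arithmetic genus $g$, with general hyperplane section $\Gamma$. Then
$$h_\Gamma(j+1)\ge\min\big(d,h_\Gamma(j)+r-1\big),\qquad g\le\sum_{j\ge1}\big(d-h_\Gamma(j)\big)\le\frac{d^2}{2(r-1)}.\tag{8}$$

Now let $X$ be as in the theorem. Then
$$g>\frac{d^2}{2\sigma}-d\ge\frac{d^2}{8r}.\tag{9}$$
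Applying (8) to the $j$-th Veronese image of $X$ in its linear span gives $h_X(j)\le4j^2r+2$.

Apply Theorem 1 with $F=\mathbb C(X)$, $C=16$ and $\tau=100$. It gives an integral variety $Y\supset X$ of degree $s=O(r)<d$ with $h_Y(100)=h_X(100)$. In particular $\dim Y\ge2$.

If $\dim Y\ge3$, then $Y$ contains a nondegenerate integral threefold. Three applications of (7) then give
$$h_Y(100)\ge(r-2)\binom{102}{3}>40000r+2,$$
a contradiction. So $Y$ is a surface.

It remains to exclude $s\ge\sigma$. Let $B\supset\Gamma$ be a general hyperplane section of $Y$. It is an integral nondegenerate curve in $\mathbb P^{r-1}$. By (7), (8) and Bézout's theorem,
$$h_B(j)-h_B(j-1)\ge\min\big(s,j(r-2)+1\big),\qquad h_\Gamma(j)=h_B(j)\ \text{ if }js<d.\tag{10}$$

Suppose $s>\sigma$. Then (10) gives $h_B(j)\ge js-O(r)$, and (8) gives $g\le d^2/(2s)+O(d)$. Comparison with (9) yields $d=O(\sigma(\sigma+1))=O(r^2)$. This is false for $c$ large.

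Suppose $s=\sigma$. Here we follow the classical argument of [EH]. By (10), $h_B(j)\ge j\sigma-\alpha+1$. Hence $p_a(B)\le\alpha$, and $d-h_\Gamma(j)\le d-j\sigma+\alpha-1$ for $j\le l$. Since $B$ has at most $\alpha<d$ singular points, $X$ is not contained in the singular locus of $Y$. So $\Gamma$ lies in the smooth locus of $B$.

By [GLP], forms of degree $j\ge\alpha+1$ cut out a complete linear system on $B$. Since $l\ge\alpha$, for $j>l$ we get
$$d-h_\Gamma(j)\le h^1\big(\mathcal O_B(j)(-\Gamma)\big)\le\max\Big(0,\ \alpha-\frac{j\sigma-d}{2}\Big).$$
The last step uses Riemann–Roch and Clifford's theorem for integral curves [EKS]. For $j=l+1$, the integer part of this bound is the last term in the definition of $\pi_\alpha$. For larger $j$ the bound is zero. By (8), $g\le\pi_\alpha(d,r)$, a contradiction. ∎

## 6. Proof of Theorem 5

Let $G$ be the ambient group and put $k=|A|$. We may assume that $C$ is an integer and that $0\in A$.

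The first step is to find a stable subspace of $\mathbb C[G]$ spanned by group elements. We use a scaling argument in the style of Kempf and Ness.

**Lemma 9.** *There is a subset $B\subset A$ with $|B|\ge k/2$ whose span $T\subset\mathbb C[G]$ is $6C$-stable.*

*Proof.* Choose $B\subset A$ minimizing $|B+B|-2C|B|$. Comparison with $A$ gives $|B|\ge k/2$. Comparison with $B'\subset B$ gives
$$|B+B|-|B'+B'|\le2C\,|B\setminus B'|.\tag{11}$$

For $w\in[0,\infty)^B$ and $x\in B+B$, define
$$m_w(x)=\min_{a+b=x}(w_a+w_b),\qquad r_w(x)=\sum_{a+b=x}\exp(-w_a-w_b),$$
where $(a,b)$ runs over ordered pairs in $B$.

Put $B_t=\{a\in B:w_a\le t\}$. If $t<m_w(x)/2$, then $x\notin B_t+B_t$. So integrating (11) with $B'=B_t$ over $t\ge0$ gives
$$\sum_xm_w(x)\le4C\sum_aw_a.$$

It follows that the function
$$w\longmapsto\sum_x\log r_w(x)+6C\sum_aw_a$$
is at least $2C\sum_aw_a$. It therefore attains a minimum on $[0,\infty)^B$, and there all its partial derivatives are nonnegative. With $\mu_a=\exp(-w_a)$ and $r=r_w$ at the minimum, this says
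$$\sum_{b\in B}\frac{\mu_a\mu_b}{r(a+b)}\le3C\qquad(a\in B).\tag{12}$$

Give $T$ the Hermitian inner product in which the vectors $e_a=\sqrt{\mu_a}\,[a]$ are orthonormal. Let $\Phi\subset T\otimes T$ be the orthogonal complement of the kernel of multiplication $T\otimes T\to T^2$. It has the orthonormal basis
$$v_x=r(x)^{-1/2}\sum_{a+b=x}\sqrt{\mu_a\mu_b}\;e_a\otimes e_b\qquad(x\in B+B).$$

Let $U\subset T$ be any subspace, and let $Q$ be the orthogonal projection onto $U^\perp$. Then
$$\dim T^2/U^2=\dim\big(\Phi\cap(U\otimes U)^\perp\big).$$
The operator $\hat Q=Q\otimes1+1\otimes Q$ is positive semidefinite, and it is at least the identity on $(U\otimes U)^\perp$. Hence
$$\dim T^2/U^2\le\sum_x\langle\hat Qv_x,v_x\rangle=2\sum_a\langle Qe_a,e_a\rangle\sum_b\frac{\mu_a\mu_b}{r(a+b)}.$$
The equality holds because, for fixed $x=a+b$, each of $a$ and $b$ determines the other. By (12), the right side is at most $6C\operatorname{tr}Q=6C\dim T/U$. ∎

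**Proposition 10.** *For every integer $j\ge1$, we have $|jA-jA|\le(2+j/C)^{O(C)}k$.*

*Proof.* Take $B$ and $T$ from Lemma 9. Lemma 7 with $E=\emptyset$ gives a subspace $W\subset T$ of dimension at most $\nu=12C+1$ with $T^3=WT^2$. So $T^j=W^{j-2}T^2$ for $j\ge2$, and
$$|jB|=\dim T^j\le\binom{j+\nu}{\nu}Ck.$$

Ruzsa's covering lemma [TV, Chapter 2] gives a set $X$ with
$$A\subset X+B-B,\qquad|X|\le|A+B|/|B|\le2C.$$
Ruzsa's triangle inequality gives $|2jB-2jB|\le|(2j+1)B|^2/|B|$. Therefore
$$|jA-jA|\le|jX|^2\,|2jB-2jB|\le2C^2\binom{j+2C}{2C}^2\binom{2j+1+\nu}{\nu}^2k.$$
The claim follows from $\binom{a+b}{a}\le(3(1+b/a))^a$. ∎

We finish with a dissociated-set argument in the spirit of Chang [Ch]. We need Sanders's Bogolyubov–Ruzsa lemma [Sa, Theorem 1.1]. It states that $2A-2A$ contains a proper coset progression $P$ of rank $O(\log^{O(1)}2C)$ with $|P|\ge\exp(-O(\log^{O(1)}2C))k$. Here *proper* means that the size equals the cardinality. We use only that $P$ has rank $O(C)$ and $|P|\ge\exp(-O(C))k$.

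Choose a maximal subset $\{a_1,\dots,a_n\}\subset A$ such that the $2^n$ translates
$$P+\sum_{i\in I}a_i,\qquad I\subset\{1,\dots,n\},$$
are pairwise disjoint. They all lie in $(n+2)A-(n+2)A$. Proposition 10 gives
$$2^n\exp(-O(C))\le(4+n/C)^{O(C)}.$$
Thus $2^{n/C}\le(4+n/C)^{O(1)}$, and so $n=O(C)$.

By maximality,
$$A\subset P-P+\sum_{i=1}^n\{-a_i,0,a_i\}.$$
The right side is a coset progression of rank $O(C)$ and size at most $3^n2^{O(C)}|P|$. Finally, $|P|\le|2A-2A|\le\exp(O(C))k$ by Proposition 10. This proves Theorem 5. ∎

## References

[BCZ] C. Bachoc, A. Couvreur, G. Zémor, *Towards a function field version of Freiman's theorem*, Algebr. Comb. 1 (2018).

[BSZ1] C. Bachoc, O. Serra, G. Zémor, *An analogue of Vosper's theorem for extension fields*, Math. Proc. Cambridge Philos. Soc. 163 (2017).

[BSZ2] C. Bachoc, O. Serra, G. Zémor, *Revisiting Kneser's theorem for field extensions*, Combinatorica 38 (2018).

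[Ch] M.-C. Chang, *A polynomial bound in Freiman's theorem*, Duke Math. J. 113 (2002).

[CS] K. Cwalina, T. Schoen, *A linear bound on the dimension in Green–Ruzsa's theorem*, J. Number Theory 133 (2013).

[CZ] A. Couvreur, G. Zémor, *Freiman's $3k-4$ theorem for function fields*, arXiv:2408.00183.

[EGH] D. Eisenbud, M. Green, J. Harris, *Higher Castelnuovo theory*, Astérisque 218 (1993).

[EH] J. Harris, with D. Eisenbud, *Curves in projective space*, Presses de l'Université de Montréal, 1982.

[EKS] D. Eisenbud, J. Koh, M. Stillman, *Determinantal equations for curves of high degree*, Amer. J. Math. 110 (1988), appendix with J. Harris.

[EL] C. Even-Zohar, S. Lovett, *The Freiman–Ruzsa theorem over finite fields*, J. Combin. Theory Ser. A 125 (2014).

[Fl] H. Flanders, *On spaces of linear transformations with bounded rank*, J. London Math. Soc. 37 (1962).

[Fr] G. A. Freiman, *Foundations of a structural theory of set addition*, Amer. Math. Soc., 1973.

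[GLP] L. Gruson, R. Lazarsfeld, C. Peskine, *On a theorem of Castelnuovo, and the equations defining space curves*, Invent. Math. 72 (1983).

[GR] B. Green, I. Z. Ruzsa, *Freiman's theorem in an arbitrary abelian group*, J. London Math. Soc. 75 (2007).

[GT] B. Green, T. Tao, *Freiman's theorem in finite fields via extremal set theory*, Combin. Probab. Comput. 18 (2009).

[HLX] X.-D. Hou, K. H. Leung, Q. Xiang, *A generalization of an addition theorem of Kneser*, J. Number Theory 97 (2002).

[Le] C. Lecouvey, *Plünnecke and Kneser type theorems for dimension estimates*, Combinatorica 34 (2014).

[Pe] I. Petrakiev, *A step in Castelnuovo theory via Gröbner bases*, arXiv:math/0604517.

[PF] *Projection and fibering in groups of bounded exponent*, arXiv:2609.13021.

[Ra] R. Raghavan, *Improved bounds for the Freiman–Ruzsa theorem*, arXiv:2512.11217.

[Sa] T. Sanders, *On the Bogolyubov–Ruzsa lemma*, Anal. PDE 5 (2012).

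[Sc] T. Schoen, *Near optimal bounds in Freiman's theorem*, Duke Math. J. 158 (2011).

[Se] O. Serra, *Doubling and volume: on a conjecture of Freiman*, lecture slides, Bordeaux, 2016.

[TV] T. Tao, V. Vu, *Additive combinatorics*, Cambridge University Press, 2006.

[TW] N. Tanısalı, M. Wessel, *High dimensional Riemann–Roch spaces in linear spaces with small squares*, arXiv:2609.06822.

[We] M. Wessel, *On Freiman's theorem in a function field setting*, arXiv:2405.10724.
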